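\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}

\title{Rounds of Bidding in Combinatorial Auctions\\ with Complementarities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}

This paper determines how many rounds of bidding are needed to allocate $m$ goods among buyers with arbitrary monotone valuations, when in each round all buyers simultaneously send messages of polynomial length. With unlimited rounds, the optimal surplus can be approximated within a factor of about $\sqrt m$. With one round the factor is almost $m$. We show that with $r$ rounds the best factor is $m/r^2$, up to logarithmic terms, until it reaches $\sqrt m$. Thus about $m^{1/4}$ rounds are necessary and sufficient for the factor $\sqrt m$. In contrast, logarithmically many rounds are known to give a polylogarithmic factor when there are no complementarities. For $r\le m^{1/50}$ and at most $m$ buyers we find the exact order, $m/(r^2\log m)$. The lower bound applies to randomized protocols, and it holds even in markets that have a competitive equilibrium. The matching protocols are deterministic. In them each buyer bids on a small family of bundles, which is revised from round to round.

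\section{Introduction}

A buyer in a combinatorial auction cannot report his value for every bundle. Holzman, Kfir-Dahav, Monderer and Tennenholtz \cite{HKMT} studied auctions in which he reports only on a small family of bundles, such as the unions of the parts of a partition. They traced the resulting loss of surplus to families of pairwise intersecting sets: the bundles that the buyers need are disjoint, but the bundles on which they bid overlap. They bounded the loss by means of semi balanced vectors, that is, fractional matchings.

Their auctions have a single round. Large auctions in practice have many, and the bids in each round depend on what was learned before. Dobzinski, Nisan and Oren \cite{DNO} asked how much of this interaction is needed for efficiency. For subadditive valuations they obtained, in $r$ rounds, a fraction of the optimal surplus of order $1/(rm^{1/(r+1)})$, up to logarithmic terms. So $O(\log m)$ rounds give a polylogarithmic approximation. Assadi \cite{Assadi} showed that this needs $\Omega(\log m/\log\log m)$ rounds.\footnote{For unit-demand buyers with much shorter messages, see \cite{DNO,ANRW}.}

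Complementarities are the main reason for bidding on bundles, but for general valuations only the two extremes of the question have been understood. With polynomial communication and no limit on the rounds, the ratio $O(\sqrt m)$ is attainable \cite{LOS,BN} and the ratio $m^{1/2-\epsilon}$ is not \cite{Nisan,NS}.\footnote{See \cite{Qiu} for a recent account of these bounds and of their counterparts with incentives.} With one round, Qiu and Weinberg \cite{QW} attain $O(m/\log m)$ by using many partitions at once, and Dobzinski, Ron and Vondr\'ak \cite{DRV} rule out $m^{1-\epsilon}$. Between the extremes, selling one bundle per round gives $O(\sqrt m+m/r)$, and so takes $\sqrt m$ rounds to reach the ratio $\sqrt m$. We know of no earlier result that excludes reaching it in two rounds.

In this paper we determine the whole tradeoff. We prove that every $r$-round protocol with polynomial messages has ratio $\Omega(m/(r^2\log m))$. We give a protocol with ratio $O(\sqrt m+m\log(mn)/r^2)$, where $n$ is the number of buyers. For $n\le m$ and $r\le m^{1/50}$ we give a second protocol, whose ratio matches the lower bound up to a constant. In particular, if $r=m^\rho$ and $n$ is polynomial in $m$, the best ratio is $m^{\max\{1-2\rho,\,1/2\}+o(1)}$. The lower bound covers every iterative auction in which a buyer answers polynomially many value or demand queries per round, whatever the pricing rule.

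Both directions have parallels in \cite{HKMT}, although our families of bundles change with time. In our hard markets all buyers can be satisfied together, but for many rounds the bundles they are able to name overlap heavily. Our first protocol builds a semi balanced vector round by round. The second takes up the use of partitions in \cite{HKMT}, here to keep the bids of different buyers apart.

We also borrow from elsewhere. Hiding a useful bundle among decoys that look alike to their owner appears in \cite{DNO,DRV}. Our induction is a round elimination argument \cite{MNSW}, of the kind used for auctions in \cite{ANRW,Assadi}. The doubling rule in the first protocol is adapted from the distributed flow algorithm of Awerbuch, Khandekar and Rao \cite{AKR}. The use of a list of partitions follows \cite{QW}.

In Section 2 we define protocols with bounded interaction. In Section 3 we construct the hard markets and prove the lower bound. In Section 4 we present the two protocols, and close with some further consequences.

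\section{Combinatorial auctions with bounded interaction}

A seller has a set $A$ of $m\ge2$ goods, and there are $n$ buyers. Buyer $i$ alone knows his {\bf valuation function} $v_i:2^A\to\mathbb R$. We assume only that $v_i(\emptyset)=0$ and that $v_i(B)\le v_i(B')$ for $B\subseteq B'$. An {\bf allocation} $\gamma$ gives pairwise disjoint bundles $\gamma_i$ to the buyers. Its {\bf surplus} is $\sum_iv_i(\gamma_i)$, and $S_{max}(v)$ denotes the largest surplus.

A {\bf protocol} is specified as follows:

$\bullet$ {\bf Rounds}: In each of $r\ge1$ rounds all buyers simultaneously write on a public blackboard.

$\bullet$ {\bf Messages}: A message consists of $C\ge1$ bits. It may depend on the buyer's valuation and on the messages of earlier rounds.

$\bullet$ {\bf Outcome}: The allocation is a function of the final blackboard.

$\bullet$ {\bf Randomness}: Messages and outcome may also depend on random coins. Without loss of generality the coins are public.

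A protocol has {\bf ratio} $\alpha$ if its expected surplus is at least $S_{max}(v)/\alpha$ for every profile $v$. It is {\bf polynomial} if $C$ is polynomial in $m$ and $n$.\footnote{As usual, a single value is assumed to take polynomially many bits. In the lower bound all values are $0$ or $1$.} We do not restrict computation, and we assume that the buyers follow the protocol. Incentive constraints can only make the lower bound harder to meet.

Suppose that each buyer $i$ has a family ${\cal F}_i$ of non empty bundles. A {\bf packing} is an allocation in which every buyer who is served receives a member of his family. Its {\bf size} is the number of buyers served. If $v_i(B)$ is $1$ when $B$ contains a member of ${\cal F}_i$, and $0$ otherwise, then $S_{max}(v)$ is the largest size of a packing.

\section{Markets that take many rounds}

The next example shows the obstacle that our construction repeats.

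\medskip
\noindent{\bf Example 1}

Each buyer sees $w$ pairs of goods, and needs one good from every pair. In each pair one good is of interest to him alone, and the other is contested by all the buyers. The goods are labeled at random, so he cannot tell which is which. Of his $2^w$ choices, exactly one avoids the contested goods.

One round of reports exposes the contested goods. But suppose that each choice comes with a further requirement of its own, concerning other goods. In the first round the buyer does not know which of these $2^w$ requirements matters, and he has no room to describe them all. So the second round starts with almost nothing known about the requirements that do matter.

\medskip
\begin{theorem}
Let $w=\lceil8\ln(8m^5C)\rceil$. Every $r$-round protocol with messages of $C$ bits, for $m$ goods and up to $m$ buyers, has ratio at least
$$\frac{m}{120\,r^2w}.$$
In particular, a polynomial protocol has ratio $\Omega(m/(r^2\log m))$.
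\end{theorem}

We describe the markets in the following subsection, and then prove the theorem.

\subsection{The construction}

Fix integers $n,w,d\ge1$. Choose a code $X\subseteq\{0,1\}^w$ of size $N\ge e^{w/8}$, in which any two words differ in at least $w/4$ places.\footnote{By Hoeffding's inequality, at most a fraction $e^{-w/8}$ of all words lie within distance $w/4$ of a given word. So the words can be chosen greedily.} The goods form disjoint sets $Z_0,\ldots,Z_d$, with $|Z_0|=n$ and $|Z_j|=(n+1)w$ for $j\ge1$.

We define {\bf types} of depth $j$, the family of bundles of each type, and a distribution $\mu_j$ on these types.

$\bullet$ A type of depth $0$ is a good $a\in Z_0$. Its family consists of the bundle $\{a\}$. The distribution $\mu_0$ is uniform.

$\bullet$ A type of depth $j\ge1$ is a pair $(u,t)$. Here $u:\{1,\ldots,w\}\times\{0,1\}\to Z_j$ is one-to-one, and $t=(t_x)_{x\in X}$ is a vector of types of depth $j-1$. Its family consists of the bundles
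$$\{u(l,x_l):1\le l\le w\}\cup B,\qquad x\in X,\quad B\mbox{ in the family of }t_x.$$
Under $\mu_j$, the map $u$ is uniform, each $t_x$ has distribution $\mu_{j-1}$, and all of these are independent.

A buyer has value $1$ for a bundle that contains a member of his family, and value $0$ otherwise. We allow his messages to depend on his whole type.

Next we define two distributions, $D_j^0$ and $D_j^1$, on profiles of $n$ types of depth $j$. Under $D_0^1$ the buyers are matched to the goods of $Z_0$ by a uniform bijection. Under $D_0^0$ they all get the same, uniformly chosen, good. For $j\ge1$ and $\theta\in\{0,1\}$, a profile is drawn from $D_j^\theta$ by the following independent choices.
\begin{enumerate}
\item Arrange $Z_j$ uniformly at random into $n+1$ sequences $P,Q_1,\ldots,Q_n$ of length $w$. We call the goods of $P$ {\bf contested}.
\item For each buyer $i$ draw a uniform word $x^i\in X$, his {\bf key}. Set
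$$u_i(l,x^i_l)=Q_i(l),\qquad u_i(l,1-x^i_l)=P(l).$$
\item Draw $Y=(Y_1,\ldots,Y_n)$ from $D_{j-1}^\theta$, and set $t_{i,x^i}=Y_i$.
\item Draw every other $t_{i,x}$ from $\mu_{j-1}$.
\end{enumerate}
Given $x^i$, the map $u_i$ is uniform. Hence $u_i$ and $x^i$ are independent. It follows by induction that, for either $\theta$, each buyer's type has distribution $\mu_j$.

\begin{proposition}
Under $D_d^1$ we always have $S_{max}=n$. Under $D_d^0$ we always have $S_{max}\le4d+1$.
\end{proposition}
\begin{proof}
A bundle in a buyer's family is obtained by choosing one word at each of the depths $d,\ldots,1$. If buyer $i$ chooses his key every time, he obtains the sets $Q_i$ of all depths and his good in $Z_0$. Under $D_d^1$ these bundles are pairwise disjoint.

Under $D_d^0$ they have a common good, so a packing contains at most one of them. Any other buyer who is served follows his keys down to some depth $j$, and there chooses a different word. That word differs from the key in at least $w/4$ places. So he takes at least $w/4$ of the $w$ contested goods of depth $j$. For each $j$ there are at most four such buyers.
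\end{proof}

\subsection{Proof of Theorem 1}

Given a protocol, consider the joint distribution of its coins and its blackboard. Let $\delta_j$ be the supremum, over $j$-round protocols with messages of $C$ bits, of the total variation distance between this distribution under $D_j^0$ and under $D_j^1$.

\begin{proposition}
For every $j$, $\ \delta_j\le j\sqrt{2nC/N}$.
\end{proposition}
\begin{proof}
Clearly $\delta_0=0$. Put $\epsilon=\sqrt{nC/(2N)}$. We show that $\delta_j\le\delta_{j-1}+2\epsilon$. The distance for a randomized protocol is an average of distances for deterministic ones, so fix a deterministic $j$-round protocol.

Let $E$ denote the choices made in steps 1 and 2. It is independent of $Y$, and its distribution does not depend on $\theta$. Let $M=(M_1,\ldots,M_n)$ be the messages of the first round. Write $p_i(\cdot\,|\,u)$ for the distribution of $M_i$ when buyer $i$ has a type drawn from $\mu_j$, conditioned on his map being $u$. Write $p_i(\cdot\,|\,u,x,y)$ for this distribution when we also condition on $t_x=y$.

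Define an {\bf ideal experiment} as follows. Draw $E$ and $Y$ as under $D_j^\theta$. Then draw the $M_i$ independently from $p_i(\cdot\,|\,u_i)$, without looking at $Y$.

\medskip
\noindent{\bf Claim 1:} For each $\theta$, the real and the ideal distributions of $(E,Y,M)$ are at distance at most $\epsilon$.

\noindent{\bf Proof of Claim 1:}

Given $E$ and $Y$, the buyers' types are independent, because the choices in step 4 are. So the real messages are independent too, with distributions $p_i(\cdot\,|\,u_i,x^i,Y_i)$. The relative entropy of the real distribution with respect to the ideal one is therefore
\begin{equation}
\sum_{i=1}^n{\mathbb E}\ \mbox{KL}\bigl(p_i(\cdot\,|\,u_i,x^i,Y_i)\,\big\|\,p_i(\cdot\,|\,u_i)\bigr).\label{kl}
\end{equation}
The variables $u_i,x^i,Y_i$ are independent, the first two are uniform, and $Y_i$ has distribution $\mu_{j-1}$. Hence, computing mutual information under $\mu_j$, the $i$th term of (\ref{kl}) equals
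$$\frac1N\sum_{x\in X}I(t_x;M_i\,|\,u)\le\frac1N\,I(t;M_i\,|\,u)\le\frac CN.$$
The first inequality holds because the $t_x$ are independent given $u$. Thus (\ref{kl}) is at most $nC/N$, and the claim follows from Pinsker's inequality. \hfill$\square$

\medskip
Now define a protocol with $j-1$ rounds, whose input is a profile $Y$ of depth $j-1$. The public coins produce $E$ and $M$ as in the ideal experiment. Buyer $i$ draws a type of depth $j$ from $\mu_j$, conditioned on having the map $u_i$, on $t_{x^i}=Y_i$, and on sending $M_i$ in the first round. (If this event is null he takes an arbitrary type.) The buyers make these draws independently. They then run rounds $2,\ldots,j$ of the given protocol, as though $M$ were on the blackboard.

\medskip
\noindent{\bf Claim 2:} If $Y$ has distribution $D_{j-1}^\theta$, then the simulated blackboard, including $M$, is at distance at most $\epsilon$ from the real blackboard under $D_j^\theta$.

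\noindent{\bf Proof of Claim 2:}

In the real experiment the types are independent given $E$ and $Y$, and each $M_i$ depends only on the type of $i$. So they remain independent given $(E,Y,M)$, and have exactly the conditional distributions used in the simulation. The two blackboards are thus obtained from $(E,Y,M)$ by the same random rule. Apply Claim 1. \hfill$\square$

\medskip
The simulated blackboards for $\theta=0$ and $\theta=1$ are at distance at most $\delta_{j-1}$. By Claim 2, the real ones are at distance at most $\delta_{j-1}+2\epsilon$.
\end{proof}

\noindent{\bf Proof of Theorem 1:}

Put $d=r+1$ and $n=\lfloor m/(3dw)\rfloor$. If $n=0$, the asserted bound is less than $1$. Otherwise $n\ge m/(12rw)$ and $d\le m$. The construction uses $n+d(n+1)w\le3dnw\le m$ goods, and we make the remaining goods worthless. Since $N\ge8m^5C$, Proposition 2 gives $\delta_d\le1/n$.

Take an $r$-round protocol with ratio $\alpha$. Add a round in which every buyer announces his value for the bundle assigned to him. The surplus is now a function of the blackboard, with values in $[0,n]$. So its expectations under $D_d^1$ and $D_d^0$ differ by at most $n\delta_d\le1$. By Proposition 1,
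$$\frac n\alpha\le(4d+1)+1=4r+6\le10r.$$
Hence $\alpha\ge n/(10r)\ge m/(120r^2w)$. \hfill$\blacksquare$

\section{Surplus and the number of rounds}

We now state the two upper bounds.

\begin{theorem}
For all $m,n,r$ there is a deterministic polynomial $r$-round protocol with ratio
$$O\left(\sqrt m+\frac{m\log(mn)}{r^2}\right).$$
\end{theorem}

\begin{theorem}
For $n\le m$ and $2\le r\le m^{1/50}$ there is a deterministic polynomial $r$-round protocol with ratio $O(m/(r^2\log m))$.
\end{theorem}

For $r=1$ the bound of Theorem 3 is that of \cite{QW}. Together with Theorem 1 we obtain:

\begin{corollary}
Consider polynomial protocols for up to $m$ buyers.
\begin{itemize}
\item For $r\le m^{1/50}$, the best ratio attainable in $r$ rounds is $\Theta(m/(r^2\log m))$.
\item To attain the ratio $O(\sqrt m)$, $\ \Omega(m^{1/4}/\sqrt{\log m})$ rounds are necessary and $O(m^{1/4}\sqrt{\log m})$ rounds are sufficient.
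\end{itemize}
\end{corollary}

Both protocols run several procedures side by side. Each procedure produces a tentative allocation, made of bundles whose values have been reported, and the seller implements the best of these. We denote its surplus by $W$.

In the first round every buyer reports $v_i(A)$. Let $V$ be the largest report; we may assume $V>0$. One tentative allocation gives all goods to a buyer who reported $V$, so $W\ge V$. Put $J=\lceil\log_2m\rceil$, and call the numbers $V/2,V/4,\ldots,V/2^J$ {\bf thresholds}. For a threshold $\lambda$ and an integer $s$, let
$${\cal F}_i(s,\lambda)=\{B:1\le|B|\le s,\ v_i(B)\ge\lambda\}.$$
A packing of size $z$ for these families has surplus at least $\lambda z$.

Throughout, $\gamma$ is a fixed optimal allocation, and the {\bf contribution} of buyer $i$ is $v_i(\gamma_i)$. At most $m$ buyers have positive contributions. So the contributions that are below the last threshold total at most $V$.

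\subsection{Proof of Theorem 2}

Large bundles are handled by the {\bf greedy procedure}. In each of the $r$ rounds, every buyer not yet served bids on his most valuable bundle of at most $\sqrt m$ unsold goods, and the highest bid is accepted.

\begin{proposition}
If the greedy procedure is run, then for every integer $s\ge0$ the buyers with $|\gamma_i|>s$ contribute at most
$$\left(2\sqrt m+1+\frac m{(s+1)r}\right)W.$$
\end{proposition}
\begin{proof}
The buyers with $|\gamma_i|>\sqrt m$ contribute at most $\sqrt m\,V$. Let $g_1\ge\cdots\ge g_r$ be the accepted bids, with $g_t=0$ if no buyer is left. Their sum is at most $W$.

Consider a buyer with $s<|\gamma_i|\le\sqrt m$. If round $t$ is the first in which he is served or a good of $\gamma_i$ is sold, then $v_i(\gamma_i)\le g_t$. Each round plays this role for at most $\sqrt m+1$ buyers. If there is no such round, then $v_i(\gamma_i)\le g_r\le W/r$, and there are at most $m/(s+1)$ buyers of this kind.
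\end{proof}

For small bundles the number of rounds can be made to depend on the size of the bundles, rather than on the number of winners.

\begin{proposition}
Let $s\ge1$ and $h=1+\lfloor\log_2n\rfloor$. There is a deterministic polynomial procedure with $sh+1$ rounds that has the following property. If all members of the families ${\cal F}_i$ have at most $s$ goods, and there is a packing of size $K$, then it finds a packing of size at least $K/(8s^2)$.
\end{proposition}
\begin{proof}
Every buyer keeps on the blackboard a list of at most $n$ members of his family, with repetitions allowed. The lists are initially empty. Let $\ell_i(a)$ be the number of entries of list $i$ that contain the good $a$, and let $\ell(a)=\sum_i\ell_i(a)$. A good is {\bf closed} if $\ell(a)\ge n$.

At the start of a round, buyer $i$ receives the quota $\max\{1,2\ell_i(a)\}$ for each good $a$. He appends bundles that avoid the goods closed at the start of the round. He continues for as long as he can without exceeding a quota or the length $n$.

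If a good is not closed, its quotas total at most $n+2\ell(a)<3n$. Hence $\ell(a)<3n$ at all times. In the language of \cite{HKMT}, the weight $1/(3n)$ on every entry is a semi balanced vector.

Let $(O_i)$ be a packing of size $K$. We claim that at the end, each of its buyers has a full list or has a closed good in $O_i$. Suppose that neither holds for $i$. Then in every round a quota prevented him from appending $O_i$. So in every round, for some $a\in O_i$, the number $\ell_i(a)$ rose from $0$ to $1$ or doubled. Since $\ell_i(a)\le n<2^h$, this happens at most $h$ times for each good. This is impossible in $sh+1$ rounds.

Let $e$ be the final number of entries. There are at most $e/n$ full lists and at most $se/n$ closed goods. The $O_i$ are disjoint, so the claim gives $K\le(s+1)e/n$.

The seller now repeatedly selects an entry, and discards the rest of its list and all entries that intersect it. Each step removes at most $n+3ns$ entries. The resulting packing has size at least
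$$\frac e{n(3s+1)}\ge\frac K{(s+1)(3s+1)}\ge\frac K{8s^2}.$$
\end{proof}

\noindent{\bf Proof of Theorem 2:}

Put
$$s=\min\left\{\left\lfloor\frac{\max\{r-2,0\}}h\right\rfloor,\ \left\lfloor\frac{m^{1/4}}{\sqrt J}\right\rfloor\right\}.$$
Run the greedy procedure. If $s\ge1$, then from the second round on also run the procedure of Proposition 4 on the families ${\cal F}_i(s,\lambda)$, for every threshold $\lambda$. This fits into $r$ rounds.

Let $K_\lambda$ be the number of buyers with $|\gamma_i|\le s$ and $v_i(\gamma_i)\ge\lambda$. Then $\lambda K_\lambda\le8s^2W$. So the buyers with $|\gamma_i|\le s$ contribute at most
\begin{equation}
V+\sum_\lambda2\lambda K_\lambda\le(1+16Js^2)W\le(1+16\sqrt m)W.\label{small}
\end{equation}
The others are covered by Proposition 3. By the choice of $s$, either $s+1\ge r/(2h)$ or $s+1\ge m^{1/4}/\sqrt J$. Therefore
$$\frac m{(s+1)r}\le\max\left\{\frac{2hm}{r^2},\ \frac{m^{3/4}\sqrt J}r\right\}\le\sqrt m+\frac{(2h+J)m}{r^2},$$
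where the last step uses the inequality of arithmetic and geometric means. The theorem follows. \hfill$\blacksquare$

\subsection{Partition-based bids and the proof of Theorem 3}

Proposition 4 advances by one good of $O_i$ at a time, whereas the markets of Section 3 give up about $\log m$ goods in each round. Partitions allow us to keep this faster pace. In this subsection $n\le m$, and $m$ exceeds a suitable absolute constant.\footnote{For bounded $m$, Theorem 3 follows from $W\ge V$.} Put
$$x=m^{1/16},\qquad K=\lceil m/x\rceil,\qquad K'=\lceil K/4\rceil.$$

\begin{proposition}
Let $k\ge2$ and $p\ge1$ be integers with $k^p\le x$. There is a list of $\lceil x^2\rceil$ partitions of $A$, each into $k$ (possibly empty) parts, with the following property. Given any $K'$ pairwise disjoint, possibly empty, sets of at most $p$ goods, there is a partition in the list each of whose parts includes at least $K'/(2x)$ of these sets.
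\end{proposition}
\begin{proof}
Form the partitions independently, placing every good in a uniformly random part. Fix the $K'$ sets. Each of them is included in a given part with probability at least $1/x$, and these events are independent. By Chernoff's bound, a given partition fails with probability at most $ke^{-K'/(8x)}\le e^{-K'/(16x)}$. So all of them fail with probability at most $e^{-xK'/16}$.

There are at most $(m+1)^{pK'}$ ways to choose the sets. Since $p\le\log_2x$, we have $p\ln(m+1)<x/16$, and the union bound completes the proof.
\end{proof}

\begin{proposition}
Let $k,p$ be as in Proposition 5, and let $s,R\le x$ be positive integers with $s\le pR/4$. There is a deterministic polynomial procedure with $R$ rounds that has the following property. If all members of the families ${\cal F}_i$ have at most $s$ goods, and there is a packing of size $K$, then it finds a packing of size at least $kR/2$.
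\end{proposition}
\begin{proof}
Put $b=4k^2s$. At the start of a round, let $H_i$ be the set of all goods that buyer $i$ has mentioned so far. A good is {\bf closed} if it has been sold, or if it belongs to at least $x^{10}$ of the sets $H_i$.

In each round, every buyer $i$ not yet served submits one list for each part $T$ of each partition of Proposition 5. The list consists of members of ${\cal F}_i$ that avoid the closed goods and are pairwise disjoint outside $H_i\cup T$. Repetitions are allowed, subject to this condition. He extends the list until it has $b$ entries, in which case it is {\bf full}, or until it cannot be extended. If the bundles submitted in the round contain a packing of size $k$, the seller sells one such packing.

Let $(O_i)_{i\in I}$ be a packing with $|I|=K$. Call $i\in I$ {\bf active} in a round if he has not been served and $O_i$ has no closed good. We always have
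$$|H_i|\le R\cdot\lceil x^2\rceil\cdot k\cdot b\cdot s\le8x^8.$$
So at most $8m/x^2$ goods are closed for belonging to many $H_i$. At most $x^3$ goods are sold, and at most $x^2$ buyers are served. Hence in every round at least $3K/4$ members of $I$ are active.

For a given round, let $Y_i$ be the set of goods of $O_i$ that buyer $i$ mentions for the first time in that round.

\medskip
\noindent{\bf Claim 1:} If $i$ is active and $Y_i\subseteq T$, then his list for $T$ is full.

\noindent{\bf Proof of Claim 1:}

Otherwise $O_i$ could not be appended. So it meets some entry in a good outside $H_i\cup T$. That good belongs to $Y_i$ and not to $T$, a contradiction. \hfill$\square$

\medskip
\noindent{\bf Claim 2:} If at least $K'$ active buyers have $|Y_i|\le p$, then the seller sells $k$ bundles in this round.

\noindent{\bf Proof of Claim 2:}

The sets $Y_i$ are pairwise disjoint. By Proposition 5 and Claim 1, there is a partition $T_1,\ldots,T_k$ such that, for each $l$, at least $K'/(2x)\ge m/(8x^2)$ buyers have a full list for $T_l$. Independently for each $l$, choose one such buyer $i_l$ uniformly, and choose an entry $B_l$ of that list uniformly. For an ordered pair $l\ne l'$ consider three events.
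\begin{itemize}
\item $i_l=i_{l'}$. This has probability at most $8x^2/m$.
\item $H_{i_l}$ meets $B_{l'}$. The at most $s$ goods of $B_{l'}$ are not closed, so this has probability at most $sx^{10}\cdot8x^2/m$.
\item $B_l$ meets $B_{l'}$ outside $H_{i_l}\cup T_l$. Given $i_l$ and $B_{l'}$, at most $s$ entries do so. Thus this has probability at most $s/b$.
\end{itemize}
Summed over all pairs, these probabilities are at most $16x^{15}/m+1/4<1$. Take an outcome in which none of the events occurs. A good common to $B_l$ and $B_{l'}$ would lie in $H_{i_l}\cup T_l$ but not in $H_{i_l}$, and so in $T_l$. By symmetry it would also lie in $T_{l'}$, which is impossible. Hence the $B_l$ form a packing. \hfill$\square$

\medskip
A buyer in $I$ has $|Y_i|>p$ in fewer than $s/p$ rounds. So the number of rounds in which more than $K/2$ members of $I$ have $|Y_i|>p$ is less than $2s/p\le R/2$. In every other round at least $K/4$ active buyers have $|Y_i|\le p$, and Claim 2 applies.
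\end{proof}

\noindent{\bf Proof of Theorem 3:}

Put $R=r-1$, $L=\lfloor\log_2x\rfloor$ and $\sigma_j=RL/2^{j+4}$. Run the greedy procedure. From the second round on, for every threshold $\lambda$ and every $j\ge1$ with $\sigma_j\ge1$, run the procedure of Proposition 6 on the families ${\cal F}_i(s,\lambda)$, with
$$s=\lfloor\sigma_j\rfloor,\qquad k=4^j,\qquad p=\lfloor L/(2j)\rfloor.$$
These parameters are admissible. Indeed, $2^j\le RL\le\sqrt x$, so $2j\le L$ and $s,R\le x$. It follows that $p\ge1$ and $k^p\le x$. Also $p\ge L/(4j)$, and hence $s\le RL/(16j)\le pR/4$.

Let {\bf class $j$} consist of the buyers with $\sigma_{j+1}<|\gamma_i|\le\sigma_j$. It has at most $m/\sigma_{j+1}$ members. There are at most $L$ classes, and together they contain all buyers with $1\le|\gamma_i|\le\sigma_1$.

If no threshold is reached by the contributions of $K$ members of class $j$, then the class contributes at most $(K-1)V+V=KV$. Otherwise, let $\lambda$ be the largest threshold that is so reached. Proposition 6 gives $W\ge\lambda4^jR/2$, and fewer than $K$ members contribute more than $2\lambda$. In either case the class contributes at most
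$$KV+\frac m{\sigma_{j+1}}\cdot\frac{4W}{4^jR}\le\left(K+2^{7-j}\frac m{R^2L}\right)W.$$
Sum over $j$, and apply Proposition 3 with $s=\lfloor\sigma_1\rfloor$ to the remaining buyers. This yields
$$S_{max}(v)\le\left(LK+\frac{128m}{R^2L}+2\sqrt m+1+\frac{32m}{RLr}\right)W.$$
We have $R\ge r/2$, $L=\Theta(\log m)$ and $r^2L^2\le x$. So each term in the parentheses is $O(m/(r^2\log m))$. \hfill$\blacksquare$

\subsection{More on the need for interaction}

One might suspect that the delay in Theorem 1 is caused by the absence of market-clearing prices. It is not.

\medskip
\noindent{\bf Remark 1}
Theorem 1 holds even if the ratio is required only in markets that have a competitive equilibrium with item prices. In particular, a polynomial protocol that guarantees a constant fraction of the optimal surplus in such markets needs $\Omega(\sqrt{m/\log m})$ rounds.

\begin{proof}
The proof of Theorem 1 uses the ratio only under $D_d^1$. In those markets there is an allocation that gives every buyer his highest possible value. At zero prices it is a competitive equilibrium.
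\end{proof}

What does cause the delay is the size of the complementary bundles.

\medskip
\noindent{\bf Remark 2}
Suppose that each buyer's value for a bundle is attained by a subset of at most $s$ of its goods. Then $O(s\log(2n))$ rounds suffice for the ratio $O(s^2\log m)$. On the other hand, the bound of Theorem 1 remains valid as long as $(r+1)w<s$.

\begin{proof}
There is an optimal allocation in which all bundles have at most $s$ goods. So the first assertion follows from Proposition 4 and the first inequality in (\ref{small}). For the second, the bundles of a type of depth $r+1$ have $(r+1)w+1$ goods.
\end{proof}

Two questions remain. When $r>m^{1/50}$, or when there are more buyers than goods, our bounds still differ by logarithmic factors. Also, unlike the bundling equilibria of \cite{HKMT}, our protocols are not claimed to be in equilibrium. We do not know whether an incentive compatible auction can attain the same tradeoff.

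\end{document}
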